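\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\wh}{\widehat}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Jacquet--Langlands transfer in arbitrary weight]{Jacquet--Langlands transfer of algebraic modular forms of arbitrary weight and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected reductive group over a totally real field which is compact modulo center at infinity. We prove that an algebraic modular form on $G$, of any weight and level, has a weak Jacquet--Langlands transfer to the quasi-split inner form, provided that at one prime it has non-critical slope along the walls containing its weight. The form may be endoscopic, and no Steinberg or supercuspidal component is required. As an application, we give a criterion for the transfer in trivial weight in terms of a single Hecke eigenvalue, valid for instance on $F_4$, $E_7$ and $E_8$. We also give an application to odd $\GSpin$ groups.
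\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a number field $F$, and let $G^*$ be its quasi-split inner form. The two groups have the same $L$-group. Langlands functoriality therefore predicts that every automorphic representation $\pi$ of $G(\A)$ has a \emph{weak transfer} to $G^*$: an automorphic representation $\pi^*$ of $G^*(\A)$ with $\pi_v^*\cong\pi_v$ for almost all $v$. For quaternion algebras this is due to Jacquet and Langlands \cite{JL70}; for all inner forms of $\GL_n$, see \cite{Bad08}.

Twisted automorphic descent realizes such correspondences explicitly, in the direction from the split group to its inner forms. This was shown by Jiang, Liu, Xu and Zhang \cite{JLXZ16} for odd orthogonal groups and by Yan \cite{Yan26} for odd $\GSpin$ groups, assuming the non-vanishing of a central $L$-value. These constructions depend on the structure of classical groups.

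For a general group one has the stable trace formula, and the difficulty is that the endoscopic terms for $G^*$ might cancel the stable term. The usual remedy is a Steinberg component, which removes the endoscopic terms; see \cite{Lab99} and \cite[\S6]{KrS23}. R\"osner and Weissauer \cite[\S7]{RW21} lift algebraic modular forms of general type, and Dalal \cite{Dal24} compares the two forms of $G_2$ in level one. When the weight is singular there is a second difficulty: non-tempered representations enter the trace formula with signs.

The purpose of this paper is to prove a transfer theorem for all groups which allows both endoscopy and singular weights. We use the trace formula and $p$-adic variation of the weight, rather than descent.

\subsection{The transfer in arbitrary weight}\label{intro-main}
Let $F$ be totally real, and assume that $G_{\rm ad}(F\otimes\R)$ is compact. Let $V=\otimes_{v\mid\infty}V_{\lambda_v}$ be an irreducible algebraic representation of $\prod_{v\mid\infty}G_{v,\C}$, with highest weights $\lambda_v$. An \emph{algebraic modular form of weight $V$} is an automorphic representation $\pi$ of $G(\A)$ with $\pi_\infty\cong V^\vee$; see \cite{Gro99}. Let $S_0$ be the finite set of places fixed in Section~\ref{sec-stf}. It does not depend on $\pi$.

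Choose a real place $v_0$, put $\lambda=\lambda_{v_0}$, and let
\[
I=\{\alpha\text{ simple}:\langle\lambda,\alpha^\vee\rangle=0\}.
\]
Choose an isomorphism $\iota:\C\to\overline{\Q}_p$, and let $\mathfrak p$ be the place of $F$ induced by $\iota\circ v_0$. We assume that
\begin{equation}\label{eq-prime}
\mathfrak p\notin S_0,\qquad F_{\mathfrak p}=\Q_p,\qquad G\text{ is split at }\mathfrak p .
\end{equation}
Let $Q=LU$ be the standard parabolic subgroup of $G_{\mathfrak p}$ such that the simple roots in $U$ are those in $I$. Let $J\subset G(\Z_p)$ be the inverse image of $Q(\mathbb F_p)$. For a cocharacter $\nu$ of the center of $L$ which is positive on $I$, put $t=\nu(p)^{-1}$. We say that $\pi$ is \emph{non-critical at} $(v_0,\iota)$ if, for some such $\nu$, the operator $[JtJ]$ has an eigenvalue $a$ on $\pi_{\mathfrak p}^J$ with
\begin{equation}\label{eq-slope}
\operatorname{ord}_p(\iota a)+\langle\lambda,\nu\rangle<\min_{\alpha\in I}\langle\alpha,\nu\rangle .
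\end{equation}

\begin{theorem}\label{thm-main}
Let $\pi$ be an algebraic modular form on $G$ of arbitrary weight and level. If $\pi$ is non-critical at one pair $(v_0,\iota)$, then $\pi$ has a weak transfer to $G^*$ with the same infinitesimal character.
\end{theorem}

\begin{remark}
The left side of \eqref{eq-slope} is the usual normalized slope, so the condition holds if $\pi$ is ordinary at one prime satisfying \eqref{eq-prime}. One expects this of every tempered $\pi$. If $I$ is empty, there is no condition. In that case Theorem~\ref{thm-regular} gives a cuspidal transfer over an arbitrary number field, with no assumption at the other archimedean places.
\end{remark}

\begin{remark}
Theorem~\ref{thm-main} falls short of the full conjecture. It says nothing about forms which are critical at every prime, and in singular weight we do not prove that the transfer is cuspidal.
\end{remark}

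The proof has three steps. In regular weight, each endoscopic term is an average of actual traces over real forms of the endoscopic group, and so it is positive. We then construct test functions on $G^*$ whose transfers preserve this positivity, so that no cancellation can occur. Finally, we approximate $\pi$ by forms of regular weight, transfer these with bounded tame level, and pass to the limit in the cohomology of $G^*$.

The averaging uses the $K$-groups of Kottwitz, Arthur and Shelstad. The local construction rests on the compatibility of endoscopy with Jacquet modules, due to Hiraga \cite{Hir04}; we prove the case we need. The last step adapts the methods of Ash--Stevens \cite{AS08}, Urban \cite{Urb11} and Hansen \cite{Han17}. The idea of interpolating a Jacquet--Langlands transfer $p$-adically is Chenevier's \cite{Che05}.

\subsection{Application to forms of trivial weight}
Let $c_{\mathfrak p}\in\wh G$ be the Satake parameter of $\pi_{\mathfrak p}$, and let $\rho$ be half the sum of the positive roots. For a dominant cocharacter $\nu$, let $r_\nu$ be the representation of $\wh G$ of highest weight $\nu$, and consider the Hecke eigenvalue
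\[
a_\nu(\pi_{\mathfrak p})=p^{\langle\rho,\nu\rangle}\tr r_\nu(c_{\mathfrak p}).
\]

\begin{corollary}\label{cor-trivial}
Let $\pi$ be an algebraic modular form with $\lambda_{v_0}=0$, and assume \eqref{eq-prime}. Suppose that $\pi_{\mathfrak p}$ is an irreducible unramified principal series, and that $\iota a_\nu(\pi_{\mathfrak p})$ is not divisible by $p$ for some strictly dominant $\nu$. Then $\pi$ has a weak transfer to $G^*$.
\end{corollary}

\subsection{Application to odd $\GSpin$ groups}
The following goes in the direction opposite to the descent of \cite{Yan26}.

\begin{corollary}\label{cor-gspin}
Let $G$ be an inner form of $\GSpin_{2n+1}$, and let $\pi$ satisfy the hypotheses of Theorem~\ref{thm-main} or of Theorem~\ref{thm-regular}. Then $\pi$ has a weak transfer to the split group $\GSpin_{2n+1}$ and a weak functorial lift to $\GL_{2n}$.
\end{corollary}

The paper is organized as follows. Section~\ref{sec-stf} states the results on endoscopy that we use. Section~\ref{sec-positive} proves the positivity of the endoscopic terms, and Section~\ref{sec-local} constructs the test functions. Section~\ref{sec-regular} treats regular weight. Theorem~\ref{thm-main} is proved in Section~\ref{sec-limit}, and the corollaries in Section~\ref{sec-app}.

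\section{The stable trace formula}\label{sec-stf}

\subsection{Notation}
In Sections~\ref{sec-stf}--\ref{sec-regular}, $F$ is any number field with a real place $v_0$. After a twist by a real character, we may assume that central characters are unitary. We also assume that $G_{\rm der}$ is simply connected; this is removed at the end of Section~\ref{sec-regular}. Every endoscopic datum of $G$ can then be written as $(H,s,\xi)$ with $\xi:{}^LH\to{}^LG$ bounded on the Weil group \cite{Lan79}.

Fix an inner twist $G\to G^*$, a pinning of $G^*$ over $F$, and a non-trivial character of $F\backslash\A$. These give a Whittaker datum. Let $S_0$ be a finite set of places, containing the archimedean places and those of small residue characteristic, outside which all these data are unramified. For $v\notin S_0$ we identify $G(F_v)$ with $G^*(F_v)$, together with their hyperspecial subgroups. For a general $G$, we take the set $S_0$ of a fixed $z$-extension.

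Orbital integrals are normalized by $|D(\gamma)|^{1/2}$, and transfer factors $\Delta$ do not include the term $\Delta_{IV}$ of \cite{LS87}. On $G^*$ we use the Whittaker normalization \cite[\S5.3]{KS99}, with the conventions of \cite{AK24}. The product of these local factors is the canonical adelic factor. Endoscopic transfers $f^H$ exist by \cite{Wal97,Ngo10}.

\subsection{Results from endoscopy}
We use the following results.

\medskip
\noindent(E1) For a connected reductive group $R$ over $F$ and an infinitesimal character $\zeta$ of $R(F\otimes\R)$, let $I^R_\zeta$ be the $\zeta$-part of the discrete part of the trace formula. Then
\[
I^R_\zeta(f)=\sum_H \iota(R,H)\sum_{\zeta'\mapsto\zeta}S^H_{\zeta'}(f^H).
\]
Here $H$ runs over the elliptic endoscopic data, each $S^H_{\zeta'}$ is a stable distribution, $\iota(R,H)>0$, and $\iota(R,R^*)=1$. See \cite{Art03}, \cite[\S3.3]{Art13} and \cite[Ch.~X]{MW16}. This relies on the weighted fundamental lemma, proved in \cite{CL12} for split groups and in the preprint \cite{HD26} for non-split groups. If $R_{\rm der}$ is not simply connected, the terms with $H\ne R^*$ involve $z$-pairs; in that case we use (E1) only when their total contribution vanishes.

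\medskip
\noindent(E2) Let $v\notin S_0$ and let $f_v$ be spherical on $G^*(F_v)$. If $H$ is ramified at $v$, then $f_v^H=0$ \cite[Prop.~7.5]{Kot86}. Otherwise $f_v^H$ is the image of $f_v$ under a homomorphism of spherical Hecke algebras \cite{Hal95,Ngo10}, multiplied by a fixed character of $H(F_v)$ if $\xi$ is ramified at $v$. Only finitely many $H$ are unramified outside a given finite set.

\medskip
\noindent(E3) Let $R$ be a real group with an elliptic maximal torus $T$. Let $\pi_0$ be a discrete series representation with parameter $\phi$, and put $E=H^1(\R,T_{\rm sc})$. Each $e\in E$ defines an inner twist $R_e\supset T$ and a discrete series representation $\pi_e$ of $R_e(\R)$ with the same Harish-Chandra parameter as $\pi_0$. A transfer factor for $R$ determines one for $R_e$.

Let $f_{\pi_e}$ be a pseudo-coefficient \cite{CD90}; we use the same cut-off along the split center for all of them. Let $\phi'$ be a tempered parameter of an endoscopic group $H$. The stable character of $\phi'$ vanishes on $f_{\pi_e}^H$ unless $\phi'$ maps to $\phi$, up to a twist along the split center. If $\phi'$ maps to $\phi$, its value is
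\[
\Delta(\phi',\pi_0)\langle s,e\rangle .
\]
Here $\phi'$ is used to regard $s$ as an element of $(\wh T/Z(\wh R))^\Gamma$, the dual group of $E$. For $H=R^*$, the constant $\Delta(\phi',\pi_0)$ is the Kottwitz sign. If $R$ is quasi-split, $\Delta$ is Whittaker normalized and $\pi_0$ is generic, then $\Delta(\phi',\pi_0)=1$ for every $H$. These results are Shelstad's \cite{She08}; see also \cite{AK24}.

\section{Positivity of the endoscopic terms}\label{sec-positive}

We say that $\zeta$ has \emph{regular weight at $v_0$} if $\langle\zeta_{v_0},\alpha^\vee\rangle$ is an integer of absolute value at least $2$ for every root $\alpha$. If $\zeta'\mapsto\zeta$, then $\zeta'$ inherits this property. In this section $R$ is a connected reductive group over $F$ which has discrete series at $v_0$, and $\zeta$ has regular weight at $v_0$.

\begin{lemma}\label{lem-cusp}
The distribution $I^R_\zeta$ is the trace on the cuspidal spectrum with infinitesimal character $\zeta$. Every representation in this spectrum is in the discrete series at $v_0$.
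\end{lemma}

\begin{proof}
By \cite{SR99}, a unitary representation with infinitesimal character $\zeta_{v_0}$ restricts on the derived Lie algebra to a sum of modules $A_{\mathfrak q}(\cdot)$. The infinitesimal character of such a module takes the value $1$ on the simple coroots of the Levi factor of $\mathfrak q$. Hence this factor is a torus, and the representation is in the discrete series.

By Frobenius reciprocity and Casselman's criterion, a discrete series representation is not a summand of a representation unitarily induced from a proper parabolic subgroup. So the terms of $I^R_\zeta$ attached to proper Levi subgroups vanish. There is no residual contribution by \cite{Wal84}.
\end{proof}

\begin{proposition}\label{prop-average}
Let $\pi_0$ be a discrete series representation of $R(F_{v_0})$ with infinitesimal character $\zeta_{v_0}$. For every test function $f$ on $R(\A^{v_0})$,
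\begin{equation}\label{eq-average}
S^{R^*}_\zeta\bigl((f_{\pi_0}\otimes f)^{R^*}\bigr)=\sum_\sigma n(\sigma)\tr\sigma(f),\qquad n(\sigma)\ge0 .
\end{equation}
The sum is over irreducible unitary representations of $R(\A^{v_0})$, finitely many of each level. If $\pi_0\otimes\sigma$ is cuspidal with infinitesimal character $\zeta$, then $n(\sigma)>0$.
\end{proposition}

\begin{proof}
The map $H^1(F,R_{\rm sc})\to\prod_{v\mid\infty}H^1(F_v,R_{\rm sc})$ is bijective, and $H^1(F_v,R_{\rm sc})$ is trivial for finite $v$ \cite[Ch.~6]{PR94}. So for each $e\in E$ there is a global cocycle in $R_{\rm sc}$ which has the class of $e$ at $v_0$ and is trivial elsewhere. Let $R_e$ be the resulting inner twist. A trivialization away from $v_0$ identifies $R_e(\A^{v_0})$ with $R(\A^{v_0})$. Normalize the transfer factors of $R_e$ from those of $R$ by means of the cocycle. They then satisfy the product formula, and away from $v_0$ they agree with those of $R$.

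Apply (E1) to $f_{\pi_e}\otimes f$ on $R_e$, and sum over $e$. If $H\ne R^*$, then $s$ is not central, so $\langle s,\cdot\rangle$ is a non-trivial character of $E$. By (E3), $\sum_ef_{\pi_e}^H=0$. On the other hand, $f_{\pi_e}^{R^*}$ is independent of $e$. Hence
\[
S^{R^*}_\zeta\bigl((f_{\pi_0}\otimes f)^{R^*}\bigr)=\frac1{|E|}\sum_{e\in E}I^{R_e}_\zeta(f_{\pi_e}\otimes f).
\]
By Lemma~\ref{lem-cusp}, this is \eqref{eq-average}, with $n(\sigma)$ the average over $e$ of the cuspidal multiplicity of $\pi_e\otimes\sigma$ on $R_e$. The finiteness is Harish-Chandra's theorem.
\end{proof}

\section{Test functions with positive transfers}\label{sec-local}

A \emph{positive series} in $m=(m_1,\dots,m_r)\in\Z_{\ge1}^r$ is an absolutely convergent sum
\[
\sum_{z\in Z_1\times\dots\times Z_r}d_z\,z_1^{m_1}\cdots z_r^{m_r},\qquad d_z\ge0,
\]
where each $Z_i\subset\C^\times$ has only finitely many elements outside any neighborhood of $0$. The coefficients are determined by the values of the sum: one isolates the exponents of largest absolute value, one variable at a time. Thus a finite sum of positive series vanishes identically only if every summand does.

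In this section $k=F_v$, $G$ denotes the quasi-split group $G^*_v$, and $(H,s,\xi)$ is any endoscopic datum over $k$. Let $T_0\subset G$ and $T_0^H\subset H$ be minimal Levi subgroups. Let $P=MN$ be a standard parabolic subgroup of $G$, and let $\nu$ be a dominant $k$-cocharacter of $T_0$ with centralizer $M$. Let $\mathcal N$ be the finite set of dominant $k$-cocharacters $\nu'$ of $T_0^H$ which correspond to a Weyl conjugate of $\nu$. Each $\nu'$ defines a standard parabolic subgroup $M'N'$ of $H$, and $M'$ is an endoscopic group of $M$. We call $\nu'$ \emph{full} if $\dim M'=\dim M$, that is, if $s$ is central in $\wh M$.

\begin{lemma}\label{lem-factor}
Let $\nu'$ be full. There are a $k$-isomorphism $j:M'\to M$ with $j\circ\nu'=\nu$ and a character $\eta$ of $M'(k)$ with the following property. Every strongly $G$-regular $\gamma'\in M'(k)$ matches $j(\gamma')$, and $\Delta(\gamma',\gamma)=\eta(\gamma')$ for every $\gamma$ stably conjugate to $j(\gamma')$.
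\end{lemma}

\begin{proof}
Identify $T_0^H$ with $T_0$ over $\bar k$ by an admissible isomorphism which takes $\nu'$ to $\nu$ and the positive roots of $M'$ to those of $M$. The two Galois actions differ by Weyl elements which fix $\nu$ and preserve the positive roots of $M$. So they coincide. Since $M'$ and $M$ are quasi-split, this gives $j$.

The restriction of $\Delta$ to $M'\times M$ is a transfer factor for $M$ \cite[I.3.1]{MW16}. As $s$ is central in $\wh M$, it is a constant times a character $\eta$ of $M'(k)$. We compute the constant on a maximal torus $T\subset M$, using the definitions in \cite{LS87}.

The character group of $Z(\wh M)/Z(\wh G)$ has a basis permuted by $\Gamma$, so $(Z(\wh M)/Z(\wh G))^\Gamma$ is connected. Hence $s$ is trivial in $\pi_0((\wh T/Z(\wh G))^\Gamma)$, and $\Delta_I=\Delta_1=1$ on the whole stable class. A root which does not come from $H$ is not a root of $M$. It pairs non-trivially with $\nu$, so it is asymmetric. Taking trivial $\chi$-data on the asymmetric roots gives $\Delta_{II}=1$. The $\epsilon$-factor in the Whittaker normalization is $1$, because $T_0^H\cong T_0$. What remains is $\Delta_2$, a character of $T(k)$. So the constant is $1$.
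\end{proof}

\begin{proposition}\label{prop-padic}
Let $k$ be non-archimedean, and let $\mathfrak s$ be a Bernstein component of $G(k)$. There are functions $f_m\in C_c^\infty(G(k))$, $m\ge1$, with the following properties.
\begin{enumerate}
\item For every $H$, the transfers $f_m^H$ can be chosen so that $\tr\sigma(f_m^H)$ is a positive series in $m$ for every irreducible representation $\sigma$ of $H(k)$.
\item For $H=G$ and $\sigma\in\mathfrak s$, this series is non-zero.
\item There is a compact open subgroup fixing a non-zero vector in every irreducible $\pi$ such that $\tr\pi(f_m)\ne0$ for some $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every $\sigma\in\mathfrak s$ has a supercuspidal constituent $\tau$ in a normalized Jacquet module $\sigma_N$ for some standard $P=MN$. Up to unramified twist there are finitely many such pairs $(P,\tau)$. We construct functions for one pair, satisfying (2) for the corresponding $\sigma$, and then add them up.

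Let $M^1$ be the subgroup of $M(k)$ generated by the compact elements, and let $\tau^1$ be an irreducible constituent of $\tau|_{M^1}$. A suitable matrix coefficient of the contragredient of $\tau^1$, extended by zero, is a cuspidal function $h_0$ such that $\tr\tau'(h_0)$ is the multiplicity of $\tau^1$ in $\tau'|_{M^1}$, for every irreducible $\tau'$.

Endoscopic transfer identifies the orbital integrals of cuspidal functions on $M$ with a direct sum, indexed by the elliptic endoscopic data, of spaces of stable orbital integrals \cite[Prop.~3.5]{Art96}, \cite[I.4.12]{MW16}. Hence there is a cuspidal function $h$ with the same stable orbital integrals as $h_0$, whose orbital integrals are constant on strongly regular stable classes. Let $M_c$ be the set of compact elements of $M(k)$. It is open, closed and stably invariant, and it contains the elliptic elements of $M^1$. So we may multiply $h_0$ and $h$ by its characteristic function without changing their orbital integrals.

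Let $a=\nu(\varpi)$, where $\varpi$ is a uniformizer. Elements of $a^mM_c$ contract $N$, and two of them are conjugate, or stably conjugate, in $G$ if and only if they are so in $M$. The conjugation map $G(k)\times a^mM_c\to G(k)$ is a submersion. Therefore there is a function $\mathcal F_G(a^m,h)\in C_c^\infty(G(k))$, supported on the conjugates of $a^mM_c$, whose orbital integrals on $a^mM_c$ are those of $h(a^{-m}\,\cdot\,)$ on $M$. Casselman's theorem \cite{Cas77} and the Weyl integration formula give
\begin{equation}\label{eq-casselman}
\tr\pi\bigl(\mathcal F_G(a^m,h)\bigr)=\sum_{\tau'}\omega_{\tau'}(a)^m\tr\tau'(h),
\end{equation}
where $\tau'$ runs over the constituents of $\pi_N$. Put $f_m=\mathcal F_G(a^m,h)$. Only finitely many Bernstein components contribute to \eqref{eq-casselman}, which proves (3).

We now compute the transfer. Suppose that $\gamma'\in H(k)$ matches a strongly regular element of $a^mM_c$. Taking valuations of eigenvalues, we see that $\gamma'$ is conjugate into $a'^mM'_c$ for a unique $\nu'\in\mathcal N$, where $a'=\nu'(\varpi)$. The transfer at $\gamma'$ is
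\[
\sum_\gamma\Delta(\gamma',\gamma)\,O^M_{a^{-m}\gamma}(h),
\]
where $\gamma$ runs over the conjugacy classes in one stable class of $M$. Let $T$ be the centralizer of $\gamma$.

Suppose that $\nu'$ is not full. If $T$ is not elliptic in $M$, every term vanishes. If $T$ is elliptic, the orbital integral is independent of $\gamma$, while $\Delta(\gamma',\gamma)$ varies by the character defined by $s\in(\wh T/Z(\wh M))^\Gamma$. This character is non-trivial, so the sum again vanishes.

If $\nu'$ is full, Lemma~\ref{lem-factor} shows that the sum is $\eta(\gamma')$ times a stable orbital integral of $h$. There we may replace $h$ by $h_0$. Thus we can take
\[
f_m^H=\sum_{\nu'\text{ full}}\eta(a')^m\,\mathcal F_H\bigl(a'^m,\ \eta\cdot(h_0\circ j)\bigr).
\]
Applying \eqref{eq-casselman} on $H$ gives
\[
\tr\sigma(f_m^H)=\sum_{\nu'\text{ full}}\ \sum_{\tau'\subset\sigma_{N'}}\bigl(\eta\,\omega_{\tau'}\bigr)(a')^m\,\tr(\tau'\otimes\eta)(h_0\circ j).
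\]
The last traces are multiplicities, which proves (1). For $H=G$ we have $\mathcal N=\{\nu\}$ and $\eta=1$, and (2) follows.
\end{proof}

Now let $k$ be archimedean. Take $M=T_0$ and $a=\nu(1/2)$, and put $a'=\nu'(1/2)$. By Shelstad's work \cite{She10}, the transfer of a stable virtual character $\Theta$ of $H(k)$ is a virtual character of $G(k)$. The stable classes of $H$ which match $a^m$ are those of the $a'^m$ for $\nu'\in\mathcal N$. So the value of the transfer at $a^m$ is
\[
\Lambda_m(\Theta)=\sum_{\nu'\in\mathcal N}\Delta(a'^m,a^m)\left|\frac{D_H(a'^m)}{D_G(a^m)}\right|^{1/2}\Theta(a'^m).
\]
The right side makes sense for every virtual character $\Theta$.

\begin{proposition}\label{prop-arch}
For every irreducible representation $\sigma$ of $H(k)$, the function $m\mapsto\Lambda_m(\Theta_\sigma)$ is a positive series. It is non-zero if $H=G$.
\end{proposition}

\begin{proof}
Every $\nu'$ is full, so $\Delta(a'^m,a^m)=\eta(a')^m$. The quotient of discriminants is the product of
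\[
|\alpha(a^m)|^{1/2}\,|1-\alpha(a^m)|^{-1}
\]
over the positive roots which do not come from $H$. Since $0<\alpha(a)<1$, this is a positive series. By \cite[\S3]{HS83}, $\Theta_\sigma(a'^m)$ is the convergent sum of the traces of $a'^m$ on the finite-dimensional spaces $\mathfrak n'^i\sigma/\mathfrak n'^{i+1}\sigma$, $i\ge0$. This is also a positive series. It is non-zero because $\sigma\ne\mathfrak n'\sigma$, by Casselman's subrepresentation theorem.
\end{proof}

\section{The transfer in regular weight}\label{sec-regular}

The uniformity of the level in the next theorem is what we need in Section~\ref{sec-limit}.

\begin{theorem}\label{thm-regular}
Let $G$ be a connected reductive group over a number field $F$, with discrete series at a real place $v_0$. Let $\pi$ be a cuspidal representation of $G(\A)$ whose infinitesimal character $\zeta$ has regular weight at $v_0$. Then there is a cuspidal representation $\pi^*$ of $G^*(\A)$ with infinitesimal character $\zeta$ such that:
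\begin{enumerate}
\item $\pi^*_v\cong\pi_v$ at every $v\notin S_0$ where $\pi_v$ is unramified;
\item $\pi^*_{v_0}$ is the generic discrete series representation with the same parameter as $\pi_{v_0}$.
\end{enumerate}
Moreover, if $\pi$ has a non-zero vector fixed by $\prod_{v\nmid\infty}K_v$, then $\pi^*$ can be chosen with one fixed by $\prod_{v\nmid\infty}K_v^*$, where $K_v^*$ depends only on $K_v$.
\end{theorem}

\begin{proof}
Let $S$ consist of $S_0$ and the places where $\pi$ is ramified, and put $S'=S\setminus\{v_0\}$. Let $c$ be the character by which the spherical Hecke algebra outside $S$ acts on $\pi$. Let $\phi$ be the parameter of $\pi_{v_0}$, which is discrete by Lemma~\ref{lem-cusp}. Let $\pi_{\rm gen}$ be the generic member of its packet on $G^*(F_{v_0})$.

By (E3), the transfer of $f_{\pi_{\rm gen}}$ to $H$ is a sum of pseudo-coefficients, one for each $\phi'\mapsto\phi$, all with coefficient $+1$. Apply (E1) to $G^*$, and Proposition~\ref{prop-average} to each $H$ and $\phi'$. For a fixed test function $f$ on $G^*(F_{S'})$, all the sums are finite, uniformly in the spherical function outside $S$. By (E2) and the linear independence of characters, we may extract the $c$-part. We obtain
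\begin{equation}\label{eq-key}
\sum_{\pi^*}m(\pi^*)\tr\pi^*_{S'}(f)=\sum_H\iota(G^*,H)\sum_\sigma n_H(\sigma)\tr\sigma(f^H),\qquad n_H(\sigma)\ge0 .
\end{equation}
On the left, $\pi^*$ runs over the cuspidal representations with infinitesimal character $\zeta$, Hecke eigenvalues $c$, and $\pi^*_{v_0}=\pi_{\rm gen}$. On the right, $\sigma$ runs over irreducible representations of $H(F_{S'})$. The same linear independence shows that each inner sum is a stable distribution.

Next apply Proposition~\ref{prop-average} with $R=G$ and $\pi_0=\pi_{v_0}$. At the finite places of $S$ use the characteristic function $1_{K_v}$. At the archimedean places of $S'$ use a function $g_v*g_v^*$ with $\pi_v(g_v)\ne0$. The $c$-part of the right side of \eqref{eq-average} is then strictly positive. Up to sign, it equals the inner sum for $H=G^*$ in \eqref{eq-key}, evaluated on the transfer of this function. Hence there is a representation $\sigma^0$ with
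\[
n_{G^*}(\sigma^0)>0,\qquad \tr\sigma^0_v\bigl(1_{K_v}^{G^*}\bigr)\ne0\quad\text{for finite }v\in S .
\]
We fix the transfer of each $1_{K_v}$ once and for all. The Bernstein component $\mathfrak s_v$ of $\sigma_v^0$ then lies in a finite set depending only on $K_v$.

At each finite $v\in S$, insert in \eqref{eq-key} the function $f_{m_v}$ attached to $\mathfrak s_v$ by Proposition~\ref{prop-padic}. The result is an identity of virtual characters at the archimedean places of $S'$, which we evaluate at the points $a_v^{m_v}$. The right side becomes
\[
\sum_H\iota(G^*,H)\sum_\sigma n_H(\sigma)\prod_{v\in S',\,v\nmid\infty}\tr\sigma_v(f_{m_v}^H)\prod_{v\in S',\,v\mid\infty}\Lambda_{m_v}(\Theta_{\sigma_v}).
\]
By the formula for $\tr\sigma_v(f^H_{m_v})$, the contributing $\sigma$ have level bounded independently of $m=(m_v)$. So this is a finite sum of positive series, by Propositions~\ref{prop-padic} and~\ref{prop-arch}. The term of $(G^*,\sigma^0)$ is non-zero. Thus the sum is non-zero for some $m$, and some $\pi^*$ contributes to the left side of \eqref{eq-key}. Its level is controlled by Proposition~\ref{prop-padic}(3).

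Finally, for a general $G$, let $1\to Z\to\widetilde G\to G\to1$ be the fixed $z$-extension, and apply the above to the pullback of $\pi$. The group $Z(\A)$ acts on the resulting representation of $\widetilde G^*(\A)$ by an automorphic character which is trivial at almost all places. Since $Z$ is an induced torus, this character is trivial and $\widetilde G^*(\A)\to G^*(\A)$ is surjective. So the representation descends to $G^*(\A)$.
\end{proof}

\section{The transfer in arbitrary weight}\label{sec-limit}

The goal of this section is to prove Theorem~\ref{thm-main}. We use the notation of Section~\ref{intro-main}, and we may assume that $I$ is not empty. Put $h=\min_{\alpha\in I}\langle\alpha,\nu\rangle$. Let $\delta$ be the sum of the roots in $U$. It is a character of $L$, trivial on the center of $G$, with $\langle\delta,\alpha^\vee\rangle>0$ for every root $\alpha$ in $U$. Put
\[
k_n=(p-1)p^n,\qquad\lambda_n=\lambda+k_n\delta\quad(n\ge1),\qquad\lambda_\infty=\lambda .
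\]
For finite $n$ the weight $\lambda_n$ is regular. Let $V_n$ be obtained from $V$ by replacing $\lambda$ by $\lambda_n$. Through $\iota$, we realize these representations over a finite extension of $\Q_p$.

\subsection{Coefficient modules}
Let $V^L_\mu$ be the representation of $L$ of highest weight $\mu$. We realize $V_\mu$ as the space of regular functions $f:G\to V^L_\mu$ with $f(\bar ulg)=lf(g)$, where $\bar u$ lies in the unipotent radical opposite to $U$. Restriction to $U$ embeds $V_\mu$ in the Banach space $A_\mu$ of $V_\mu^L$-valued power series in the root coordinates of $U$ which converge on the closed unit polydisc. The image contains the constant functions.

Let $L^+$ be the set of $l\in L(\Q_p)$ with $l^{-1}U(\Z_p)l\subset U(\Z_p)$. The monoid $\Sigma=JL^+J$ acts on $A_\mu$, extending its action on $V_\mu$: if $ug=\bar u\,l(g,u)\,u'$, then
\[
(gf)(u)=l(g,u)f(u').
\]
The group $J$ acts by isometries. The operator $\mu(t)^{-1}t$ multiplies the coordinate of a root $\alpha$ by $p^{\langle\alpha,\nu\rangle}$. Hence it is compact, and
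\begin{equation}\label{eq-norm}
\|\mu(t)^{-1}t\|\le p^{-h}\quad\text{on }A_\mu/V_\mu .
\end{equation}

Let $A_n=A_{\lambda_n}\otimes\bigotimes_{v\ne v_0}V_{\lambda_v}$. Since $V^L_{\lambda_n}=V_\lambda^L\otimes\delta^{k_n}$, all the $A_n$ have the same underlying Banach space. We have $\delta(l(g,u))=p^{d(g)}\epsilon_g(u)$, where $d:\Sigma\to\Z$ is a homomorphism and $\epsilon_g$ is congruent modulo $p$ to a constant unit. For finite $n$, we twist the action of $\Sigma$ on $A_n$ and $V_n$ by $p^{-k_nd(g)}$. The action of $g$ on $A_n$ is then $\epsilon_g^{k_n}$ times its action on $A_\infty$. So it converges in norm to the latter.

\subs{Cohomology and slopes}
Choose a neat level $K=J\prod_{v\ne\mathfrak p}K_v$ with $\pi^K\ne0$. Let $S$ be a finite set, not containing $\mathfrak p$, which contains $S_0$, the other places above $p$, and all $v\ne\mathfrak p$ where $K_v$ is not the fixed hyperspecial subgroup. Define a neat level $K^*$ for $G^*$ by taking $K_v^*$ as in Theorem~\ref{thm-regular} for finite $v\in S$, shrunk if necessary, and the same components as $K$ elsewhere. Let
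\[
\T=\mathcal H^{S\cup\{\mathfrak p\}}\otimes\mathcal H(J\backslash\Sigma/J),
\]
where the first factor is the spherical Hecke algebra. The second factor is commutative, and becomes the spherical Hecke algebra of $L$ when $[JtJ]$ is inverted. The part of the $J$-fixed vectors on which $[JtJ]$ is invertible is identified with the $L(\Z_p)$-fixed vectors in the Jacquet module for the opposite parabolic subgroup $\bar Q$ \cite[\S\S6--7]{BK98}.

Let $H^*(K,-)$ denote the cohomology of the locally symmetric space of $G$ of level $K$, formed with the identity component of a maximal compact subgroup. We define $H^*(K^*,-)$ in the same way for $G^*$. A triangulation of the Borel--Serre compactification gives a bounded complex $C^\bullet(A)$ computing this cohomology, whose terms are finite sums of copies of the coefficient module $A$. The differentials, and chain-level lifts of the Hecke operators, are given by matrices over the monoid ring which do not depend on $A$. For $[JtJ]$, the entries at $\mathfrak p$ are supported on $JtJ$. See \cite[\S4.2]{Urb11} and \cite[\S2.1]{Han17}. Consequently these operators on $C^\bullet(A_n)$ converge in norm to those on $C^\bullet(A_\infty)$.

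Let $u_n$ be the lift of $\lambda(t)^{-1}[JtJ]$ on $C^\bullet(A_n)$, for either group. It is compact. By \eqref{eq-slope} we can choose a rational number $h'$ with
\[
\operatorname{ord}_p(\iota a)+\langle\lambda,\nu\rangle<h'<h
\]
which is not a slope of $u_\infty$ on any term of the two complexes. Let $e_n$ be the Riesz projector onto the finite-dimensional part of slope less than $h'$ \cite{Ser62}. It is a Laurent coefficient of the resolvent of $u_n$ on the circle of radius $p^{-h'}$, or the complement of one. Hence $e_n\to e_\infty$ in norm. For large $n$ we use $e_n$ to identify $e_\infty C^\bullet(A_\infty)$ with $e_nC^\bullet(A_n)$ as graded vector spaces.

By \eqref{eq-norm}, there is no part of slope less than $h'$ for the coefficients $A_n/V_n$. Therefore, for both groups and all $n\le\infty$,
\begin{equation}\label{eq-control}
e_nH^*(V_n)=e_nH^*(A_n).
\end{equation}

\subsection{Approximation on $G$}
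The representation $\pi$ and the eigenvalue $a$ give a character $c$ of $\T$ occurring in $e_\infty H^0(K,V)$.

\begin{lemma}\label{lem-approx}
After passing to a subsequence, there are characters $c_n$ of $\T$ occurring in $e_nH^0(K,V_n)$ such that $c_n(T)\to c(T)$ for all $T\in\T$. For large $n$, any automorphic representation $\pi_n$ of $G(\A)$ which gives rise to $c_n$ is unramified at $\mathfrak p$.
\end{lemma}

\begin{proof}
Since $G_{\rm ad}(F\otimes\R)$ is compact and $K$ is neat, the arithmetic groups involved are central. They act trivially on $V$, hence on every $A_n$. So $H^0(K,A_n)$ is a sum of a fixed number of copies of $A_n$. We thus have convergent actions of $\T$ on the finite-dimensional spaces $e_nH^0(K,A_n)$.

Choose $T_0\in\T$ separating the characters which occur for $n=\infty$. Choose common eigenvectors of norm $1$ whose $T_0$-eigenvalues tend to $c(T_0)$. They are defined over extensions of $\Q_p$ of bounded degree, so a subsequence converges. The limit is an eigenvector with character $c$. Together with \eqref{eq-control}, this proves the first assertion.

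The character $c_n$ determines an unramified representation of $L(\Q_p)$ in the Jacquet module of $\pi_{n,\mathfrak p}$. Let $\chi_n$ be its Satake character. The $c_n$ converge and $c([JtJ])\ne0$. Undoing the twist, we find
\[
\operatorname{ord}_p\chi_n(\beta(p))=k_n\langle\delta,\beta\rangle+O(1)
\]
for every cocharacter $\beta$. For large $n$ it follows that $\chi_n(\alpha^\vee(p))\notin\{1,p,p^{-1}\}$ for all roots $\alpha$ in $U$, and that $w\chi_n\in W_L\chi_n$ only when $w\in W_L$.

The representation $\pi_{n,\mathfrak p}$ embeds in $\Ind_{\bar Q}^G\sigma$ for some irreducible $\sigma$ with cuspidal support $\chi_n$. We claim that this induced representation is irreducible. By the second property and the geometric lemma, $\sigma$ is the only constituent of its Jacquet module with cuspidal support $\chi_n$, and it occurs once. Every irreducible subrepresentation of $\Ind_{\bar Q}^G\sigma$, and every irreducible quotient of $\Ind_Q^G\sigma$, has $\sigma$ in its Jacquet module for $\bar Q$. By the first property, the standard intertwining operator between the two is an isomorphism. The claim follows.

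Hence $\pi_{n,\mathfrak p}=\Ind_{\bar Q}^G\sigma$, and $\sigma$ is the unramified representation determined by $c_n$. So $\pi_{n,\mathfrak p}$ is unramified.
\end{proof}

\subsection{Passage to the limit on $G^*$}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Each $\pi_n$ has regular weight at $v_0$. Theorem~\ref{thm-regular} and Lemma~\ref{lem-approx} give a cuspidal representation $\pi_n^*$ of $G^*(\A)$ with $K^*$-fixed vectors which is isomorphic to $\pi_n$ outside $S$, including at $\mathfrak p$. Its archimedean component is unitary up to a twist, and has the infinitesimal character of $V_n^\vee$. So it is cohomological for $V_n$ \cite{SR99,VZ84}. Cuspidal cohomology injects into ordinary cohomology \cite{Bor81}. By \eqref{eq-control}, it follows that $c_n$ occurs in $e_nH^*(K^*,A_n)$.

Suppose that $c$ does not occur in the finite-dimensional space $e_\infty H^*(K^*,A_\infty)$. Then there is $T\in\T$ such that $T-c(T)$ is invertible on this space. Let $\widetilde T$ be a chain-level lift of $T$, and consider the mapping cone of
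\[
e_n\bigl(\widetilde T-c_n(T)\bigr)e_n:\ e_nC^\bullet(A_n)\longrightarrow e_nC^\bullet(A_n),
\]
where $c_\infty=c$. These cones are complexes on a fixed finite-dimensional graded space, and their differentials converge. The limit is acyclic. Since the rank of a matrix is lower semicontinuous, the cones are acyclic for all large $n$. Then $T-c_n(T)$ is invertible on $e_nH^*(K^*,A_n)$, which is a contradiction.

Hence $c$ occurs in $e_\infty H^*(K^*,A_\infty)$, and so in $H^*(K^*,V)$ by \eqref{eq-control}. By Franke's theorem \cite{Fra98}, this is the relative Lie algebra cohomology of the space of automorphic forms on $G^*$ with coefficients in $V$. Therefore some automorphic representation of $G^*(\A)$ has the infinitesimal character of $V^\vee$ and the Hecke eigenvalues $c$ outside $S\cup\{\mathfrak p\}$. This is the required transfer.
\end{proof}

\section{Applications to trivial weight and to odd $\GSpin$ groups}\label{sec-app}

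\begin{proof}[Proof of Corollary~\ref{cor-trivial}]
Here $I$ is the set of all simple roots and $J$ is an Iwahori subgroup. Let $\chi$ be the Satake character of $\pi_{\mathfrak p}$. Put $\nu^*=-w_0\nu$, where $w_0$ is the longest Weyl element, and take $t=\nu^*(p)^{-1}$. Since $\pi_{\mathfrak p}$ is a full principal series, the eigenvalues of $[JtJ]$ on $\pi_{\mathfrak p}^J$ are
\[
p^{\langle\rho,\nu\rangle}\chi\bigl((w\nu)(p)\bigr),\qquad w\in W .
\]
Every weight of $r_\nu$ lies in the convex hull of $W\nu$. So one of these eigenvalues has valuation at most $\operatorname{ord}_p\iota a_\nu(\pi_{\mathfrak p})$, which is less than $1$. As $\langle\alpha,\nu^*\rangle\ge1$ for every simple root $\alpha$, condition \eqref{eq-slope} holds and Theorem~\ref{thm-main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-gspin}]
The quasi-split inner form is the split group $\GSpin_{2n+1}$, so the first assertion is a special case of the two theorems. The transfer is a constituent of a representation induced from a cuspidal representation of a Levi subgroup $\prod_i\GL_{n_i}\times\GSpin_{2m+1}$. The last factor has a weak lift to $\GL_{2m}$ by Cai, Friedberg and Kaplan \cite{CFK24}. Form the isobaric sum of this lift, the representations of the $\GL_{n_i}$, and their contragredients twisted by the central character. This is a weak lift of $\pi$ to $\GL_{2n}$.
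\end{proof}

\end{document}
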